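\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=24mm]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\wG}{\widetilde\Gamma}
\newcommand{\gv}{\mathrm{gv}}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\Sym}{Sym}

\title{\textbf{The Godbillon--Vey class and concordance of foliations with countably many corners}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the homotopy type of Haefliger's classifying space for a pseudogroup of piecewise smooth homeomorphisms of the line. Its elements are smooth outside a countable closed set, and the logarithms of their derivatives differ by locally constant functions from continuous functions of finite $p$-variation, for some $p<2$. The only nonzero homotopy groups are $\pi_2=\pi_3=\R$, and the $k$-invariant is the cup square. In every dimension, two smooth cooriented codimension-one foliations are concordant in this class if and only if their Godbillon--Vey classes agree. When the continuous functions are kept as part of the structure, the Godbillon--Vey map to $K(\R,3)$ is a weak equivalence. We also compute the integral homology of the corresponding group of compactly supported homeomorphisms.
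\end{abstract}

\setcounter{section}{-1}
\section{Introduction}\label{sec:intro}

Concordant codimension-one foliations have the same Godbillon--Vey class \cite{GV}. Does this class determine a foliation up to concordance? More strongly, is the Godbillon--Vey map from Haefliger's classifying space to $K(\R,3)$ a weak equivalence? We answer both questions affirmatively, in every dimension, once the transition maps are allowed to have countably many corners. We do not decide them for smooth transition maps.

Fix $r\in\{1,2,\ldots,\infty\}$ and a real number $P$ with $1<P\le2$. The $p$-variation of a function $u$ on an interval is
\[
 |u|_p\coloneqq\sup_{t_0<\cdots<t_n}\Bigl(\sum_{j=1}^n|u(t_j)-u(t_{j-1})|^p\Bigr)^{1/p}.
\]
An increasing embedding $g$ of a compact interval $J$ in $\R$ is \emph{admissible} if there are a countable closed set $Z\subset J$ and a continuous function $u:J\to\R$ such that
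\begin{enumerate}
\item $g$ is of class $C^r$ with positive derivative on $J\setminus Z$;
\item $\log g'-u$ is locally constant on $J\setminus Z$;
\item $|u|_p<\infty$ for some $p\in[1,P)$.
\end{enumerate}
We call $u=u_g$ a \emph{distortion} of $g$. Two distortions differ by a continuous function with countable image, hence by a constant. Up to constants, $u_{hg}=u_h\circ g+u_g$. The germs of admissible maps therefore form an \'etale groupoid $\Gamma$ over $\R$. The germs of pairs $(g,u)$, composed by the same rule, form an \'etale groupoid $\wG$.

For $r\ge2$, let $\Gamma^r$ be the groupoid of germs of increasing $C^r$ diffeomorphisms. It is contained in $\Gamma$, and $g\mapsto(g,\log g')$ embeds it in $\wG$. A cooriented codimension-one $C^r$ foliation defines a $\Gamma^r$-structure. For an \'etale groupoid $\cG$, two $\cG$-structures on a manifold $M$ are \emph{concordant} if they are the ends of a $\cG$-structure on $M\times[0,1]$. Concordance classes correspond to homotopy classes of maps $M\to B\cG$ \cite{Haefliger}.

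Thurston proved that $\gv:\pi_3B\Gamma^\infty\to\R$ is surjective \cite{Thurston}, and Morita studied the map $B\Gamma^\infty\to K(\R,3)$ in higher degrees \cite{Morita}. The invariant is known to be complete on Thurston's examples; see Kitano, Mitsumatsu and Morita \cite{KMM} for this theorem of Tsuboi and its analytic version. In class $C^1$ the classifying space is contractible \cite{TsuboiC1}. In the piecewise linear class it is the join $K(\R,1)*K(\R,1)$, whose third homotopy group is $\R\otimes_\Z\R$ \cite{Greenberg}. Ghys \cite{Ghys}, Hurder and Katok \cite{HK}, and Tsuboi \cite{TsuboiArea} extended the invariant below class $C^2$, the last by means of $p$-variation.

The closest earlier result is Tsuboi's characterization in dimension three \cite{TsuboiCob}. Working in his enlarged class, he showed that the Godbillon--Vey number vanishes exactly when the foliation is cobordant to a limit of null-cobordant foliations. In that class the jumps of $\log g'$ count towards the variation and contribute to the invariant, whereas here they are unrestricted and are discarded. With this change, no limit and no restriction on the dimension are needed.

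\begin{theorem}[Completeness of the Godbillon--Vey class]\label{thm:concordance}
Let $r\ge2$, and let $\mathcal F_0,\mathcal F_1$ be cooriented codimension-one $C^r$ foliations, or $\Gamma^r$-structures, on a manifold $M$. They are concordant as $\Gamma$-structures if and only if $\gv(\mathcal F_0)=\gv(\mathcal F_1)$ in $H^3(M;\R)$.
\end{theorem}

One may take $r=\infty$ and $P$ arbitrarily close to $1$. Some condition on $\log g'$ is necessary: if only condition~1 is imposed, all structures become concordant (Proposition~\ref{prop:nobound}). Theorem~\ref{thm:concordance} follows from a description of the two classifying spaces.

\begin{theorem}[The homotopy type]\label{thm:type}
The space $B\Gamma$ is weakly equivalent to the homotopy fiber of the cup square $K(\R,2)\to K(\R,4)$. The Godbillon--Vey class extends to $B\wG$, and
\[
 \gv:B\wG\longrightarrow K(\R,3)
\]
is a weak equivalence.
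\end{theorem}

Let $G$ be the discrete group of compactly supported homeomorphisms of $\R$ that are admissible on compact intervals. The \emph{total nonlinearity} $\nu(g)\coloneqq u_g(+\infty)-u_g(-\infty)$ is a homomorphism $G\to\R$, of the kind used by Mather in \cite{MatherIII}. It accounts for the second homotopy group of $B\Gamma$.

\begin{theorem}[The homology of the group]\label{thm:group}
For every $n>0$,
\[
 H_n(G;\Z)\cong\bigoplus_{a+2b=n}{\textstyle\bigwedge^a_\Q}\R\otimes_\Q\Sym^b_\Q\R .
\]
\end{theorem}

In Section~\ref{sec:comparison} we replace $B\Gamma$ by the nerve of a category of intervals and map it to a simplicial model of the homotopy fiber. Section~\ref{sec:sums} extends this map to families with prescribed bounds and defines infinite sums in their homotopy groups. It adapts the loop-space theorem of Mather and Segal \cite{MatherInt,Segal} and Mather's infinite repetition argument \cite{MatherVan}.

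Section~\ref{sec:main} proves that the first possibly nonzero relative homology group vanishes. We show that a relative cycle is homologous to one with $O(2^{pk})$ cells of size $O(2^{-k})$, and we add up the homologies between consecutive values of $k$. The idea of subdividing a cycle and placing all scales on one line comes from Tsuboi's $C^1$ theorem \cite{TsuboiC1}. To keep the number of cells small in every degree, we round the cocycles to lattices and fill the resulting cycles in the rational two-sphere.

\medskip
\noindent\textbf{Notation and standing assumptions.} All variation exponents lie in $[1,P)$. Chains and cochains are normalized, homology has integer coefficients, and $\|c\|_{\ell^1}$ is the sum of the absolute values of the coefficients of a chain $c$. We write $\N$ for the nerve and do not distinguish a simplicial set from its realization. By simplicial approximation, every map from a sphere to the nerve of a small category is homotopic to one induced by a functor from a finite poset whose nerve triangulates the sphere \cite[\S III.4]{GJ}. A map is \emph{flat} if it is admissible with constant distortion on every compact subinterval of its domain. Piecewise linear maps are flat.

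\section{Categories of intervals and the comparison map}\label{sec:comparison}

We first give a simplicial model for each classifying space. The distortions then define two cochains on this model, and these are the components of the comparison map.

\subsection{A model with compact intervals}

Let $\cG$ be one of $\Gamma^r$, $\wG$, $\Gamma$. The category $\cO_\cG$ has the bounded open intervals as objects. A morphism $U\to U'$ is a continuous section of the source map of $\cG$ over $U$ whose targets lie in $U'$. By a theorem of Segal and Moerdijk, $B\cG$ is naturally weakly equivalent to $\N\cO_\cG$ \cite{Segal,Moerdijk}.

Let $\cE_\cG$ be the category of compact intervals of positive length, in which a morphism $J\to J'$ is a germ along $J$ of a continuous section that carries $J$ into $J'$. We put
\[
 \cE\coloneqq\cE_\Gamma,\qquad X\coloneqq\N\cE .
\]

\begin{lemma}\label{lem:compact}
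Passing to interiors gives a weak equivalence $\N\cE_\cG\to\N\cO_\cG$.
\end{lemma}
\begin{proof}
By Quillen's Theorem~A \cite{Quillen} it suffices to show that, for each open interval $U$, the category of pairs $(J,f:\operatorname{int}J\to U)$ is contractible. It is nonempty. Let $v\mapsto(J_v,f_v)$ be a functor into it from a finite poset. Starting with the minimal elements, choose compact intervals $J_v'\subset\operatorname{int}J_v$ such that the morphisms carry $J_v'$ into $J_w'$ for $v\le w$. Choose a compact interval $J_*\subset U$ containing every $f_v(J_v')$. The inclusions and the germs of the $f_v$ give natural transformations $J_v\leftarrow J_v'\to J_*$. The functor is therefore nullhomotopic.
\end{proof}

For a morphism $g:J\to J'$ of $\cE$, let $|g|_p\in[0,\infty]$ be the infimum of the $p$-variations of $u_g$ on neighborhoods of $J$. It is nonincreasing in $p$, and $|hg|_p\le|h|_p+|g|_p$. For $g\in G$ we use the variation on the whole line. Conjugation by a flat homeomorphism preserves these numbers.

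We need two facts about continuous functions $u,v$ of finite $p$-variation. First, the $p$-th power of the variation of $u$ on $[a,b]$ is continuous in $(a,b)$ and superadditive in the interval \cite[Proposition~5.8]{FV}. Second, since $p<2$, the Riemann--Stieltjes integral $\int v\,du$ exists, and Young's inequality \cite{Young} gives
\begin{equation}\label{eq:young}
 \Bigl|\int_a^b\bigl(v-v(a)\bigr)\,du\Bigr|\le C_p\,|u|_p\,|v|_p .
\end{equation}

\subsection{The comparison map}

Let $Y$ be the simplicial set whose $n$-simplices are the pairs
\[
 (F,\gamma)\in Z^2(\Delta^n;\R)\times C^3(\Delta^n;\R),\qquad \delta\gamma=F\smile F .
\]
It is the pullback of the path fibration $\delta:C^3\to Z^4$ along the cup square $Z^2\to Z^4$. Thus it is a Kan complex modeling the homotopy fiber in Theorem~\ref{thm:type}. A map from a simplicial set $S$ to $Y$ is a pair of cochains on $S$ satisfying the same equations.

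Consider a simplex $J_0\to\cdots\to J_n$ of $X$, with composites $g_{ab}:J_a\to J_b$. Identify each $J_a$ with its image in $J_n$ and denote its left endpoint by $x_a$. Let $v_{ab}$ be the distortion of $g_{ab}$ on $J_a$ that vanishes at $x_a$. Define
\begin{equation}\label{eq:cochains}
 F_{012}\coloneqq v_{12}(x_0),\qquad
 \gamma_{0123}\coloneqq\int_{x_1}^{x_0}v_{23}\,dv_{12}.
\end{equation}

The \emph{$p$-size} of a simplex of $X$ is $\max_{a\le b}|g_{ab}|_p$. The $p$-size of a simplex of $Y$, which does not depend on $p$, is the least $\eta\ge0$ such that $|F|\le\eta$ and $|\gamma|\le\eta^2$ on its faces.

\begin{lemma}\label{lem:comparison}
The cochains \eqref{eq:cochains} define a simplicial map $\Phi:X\to Y$. It increases $p$-sizes by at most a factor depending only on $p$.
\end{lemma}
\begin{proof}
Both cochains vanish on degenerate simplices. The function $v_{ab}+v_{bc}-v_{ac}$ is constant on $J_a$, and evaluation at $x_a$ shows that it equals $F_{abc}$. Hence
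\[
 (\delta F)_{0123}=F_{123}-(v_{23}-v_{13}+v_{12})(x_0)=0 .
\]
Using $dv_{13}=dv_{12}+dv_{23}$, we also obtain
\begin{align*}
 (\delta\gamma)_{01234}
 &=\int_{x_1}^{x_0}\bigl(-v_{34}\,dv_{23}+v_{34}\,dv_{13}-v_{24}\,dv_{12}+v_{23}\,dv_{12}\bigr)\\
 &=\int_{x_1}^{x_0}(v_{23}+v_{34}-v_{24})\,dv_{12}=F_{012}F_{234}.
\end{align*}
The bound on sizes follows from $\sup|v_{ab}|\le|g_{ab}|_p$ and \eqref{eq:young}.
\end{proof}

For a map $y=(F,\gamma):S\to Y$ and cochains $a\in C^1(S;\R)$, $b\in C^2(S;\R)$, put
\begin{equation}\label{eq:gauge}
 y^{a,b}\coloneqq\bigl(F+\delta a,\ \gamma+a\smile F+F\smile a+a\smile\delta a+\delta b\bigr).
\end{equation}
By the Leibniz rule this is again a map to $Y$.

\begin{lemma}\label{lem:gauge}
\begin{enumerate}
\item There is a homotopy $S\times\Delta^1\to Y$ from $y$ to $y^{a,b}$ with the following property. If $y$ has size at most $\eta$ on a simplex $\sigma$, and $|a|\le\eta$, $|b|\le\eta^2$ on its faces, then the homotopy has size at most $4\eta$ on $\sigma\times\Delta^1$.
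\item Two maps $(0,\gamma_0),(0,\gamma_1):S\to Y$ are homotopic if and only if the cocycles $\gamma_0,\gamma_1$ are cohomologous.
\end{enumerate}
\end{lemma}
\begin{proof}
For part~1, regard $a,b$ as cochains on $S\times\{1\}$, extend them by zero to $S\times\Delta^1$, and apply \eqref{eq:gauge} to the pullback of $y$.

Part~1 shows that cohomologous cocycles give homotopic maps. Conversely, let $(F,\gamma)$ be a homotopy. Since $F$ vanishes at the ends, $F=\delta\theta$ for some $\theta$. The cocycle $\gamma-F\smile\theta$ on $S\times\Delta^1$ restricts to $\gamma_0$ and $\gamma_1$.
\end{proof}

\section{Loop spaces and infinite sums}\label{sec:sums}

The induction in Section~\ref{sec:main} needs uniform bounds on fillings. We obtain them by working with families of morphisms. In this section we identify the homology of the loop space of such a category of families, and use it to add infinitely many small homotopy classes.

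\subsection{Weighted families and their loop spaces}

A \emph{weight} is a family $\eps=(\eps_i)_{i\in I}$ of positive numbers indexed by a countable set. Let $\cE(\eps)\subset\cE^I$ be the subcategory containing all objects and those morphisms $(g_i)$ for which
\begin{equation}\label{eq:bound}
 \sup_{i\in I}|g_i|_p/\eps_i<\infty\quad\text{for some }p<P .
\end{equation}
Put $X(\eps)\coloneqq\N\cE(\eps)$. It is connected, because affine maps make all objects isomorphic. Let $A_j\subset\R^I$ be the group of families that are $O(\eps_i^j)$. Define $Y(\eps)$ in the same way as $Y$, with $F$ taking values in $A_1$ and $\gamma$ in $A_2$. Lemma~\ref{lem:comparison} gives a map
\[
 \Phi:X(\eps)\longrightarrow Y(\eps).
\]
A finite partition of $I$ decomposes this map as a product. When $I$ is a point we recover $X\to Y$.

For a family of open intervals $U=(U_i)$, let $G_U(\eps)$ be the group of families $(g_i)\in G^I$ satisfying \eqref{eq:bound} in which $g_i$ has compact support in $U_i$. We write $G(\eps)$ when every $U_i$ is $(-\infty,0)$. Total nonlinearity gives a homomorphism $\nu:G(\eps)\to A_1$.

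\begin{lemma}\label{lem:inclusion}
If $U_i\subset U_i'$ for all $i$, then $G_U(\eps)\to G_{U'}(\eps)$ is a homology isomorphism.
\end{lemma}
\begin{proof}
A piecewise linear element of $G_{U'}(\eps)$ conjugates any given finitely generated subgroup into $G_U(\eps)$. This proves surjectivity. Given a finitely generated subgroup $H\le G_U(\eps)$, choose flat homeomorphisms $U_i'\to U_i$ that are the identity on the supports of its elements. They induce an isomorphism $G_{U'}(\eps)\to G_U(\eps)$ that fixes $H$ pointwise. This proves injectivity.
\end{proof}

\begin{proposition}[The loop space]\label{prop:loop}
There is a homology equivalence $BG(\eps)\to\Omega X(\eps)$, compatible with restriction to subsets of $I$. In particular, $X(\eps)$ is simply connected. The composite
\[
 H_1(G(\eps))\cong\pi_2X(\eps)\xrightarrow{\Phi_*}\pi_2Y(\eps)=A_1
\]
is $\nu$ up to sign.
\end{proposition}
\begin{proof}
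All choices are made separately for each $i$, and we omit this index. Let $\cL$ be the category with the same objects as $\cE(\eps)$ and the following morphisms $J\to J'$: germs along $(-\infty,\max J]$ of admissible embeddings that are the identity near $-\infty$ and carry $J$ into $J'$. We impose \eqref{eq:bound} on the variation along this half-line. Restriction gives a functor $R:\cL\to\cE(\eps)$.

The category $\cL$ is contractible. Indeed, let $v\mapsto J_v$ be a functor from a finite poset. Choose $c$ such that all the $J_v$ lie to the right of $c+2$ and all the morphisms are the identity on $(-\infty,c+2]$. The inclusions $J_v\subset[c,\max J_v]\supset[c,c+1]$ are natural transformations connecting the functor to a constant one.

Every morphism $f:J\to J'$ of $\cE(\eps)$ lifts to $\cL$. To see this, choose a representative on a neighborhood of $J$ with variation at most $|f|_p+\eps$, and continue it piecewise linearly to the left. The group $G_J\coloneqq G_{(-\infty,\min J)}(\eps)$ acts freely and transitively on the lifts by precomposition. It is also the endomorphism monoid of $(J,\mathrm{id})$ in the comma category $J\backslash R$. By Theorem~A, the inclusion $BG_J\to\N(J\backslash R)$ is a weak equivalence.

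Let $e:J_0\to J$ be a morphism with lift $\widetilde e$. The functor $J\backslash R\to J_0\backslash R$ corresponds to the homomorphism $G_J\to G_{J_0}$, $g\mapsto\widetilde e^{-1}g\widetilde e$. This is an isomorphism followed by an inclusion as in Lemma~\ref{lem:inclusion}, so it is a homology isomorphism. When all these transition functors are homology equivalences, the homological form of Quillen's Theorem~B states that $\N(J\backslash R)$ maps by a homology equivalence to the homotopy fiber of $\N R$; see \cite{McDuffSegal} and \cite[\S IV.5]{GJ}. This fiber is $\Omega X(\eps)$. Taking $J=[0,1]$ gives the first assertion.

Finally, the cochain $\theta(g:J\to J')=u_g(-\infty)-u_g(\min J)$ on $\N\cL$ satisfies $\delta\theta=R^*F$ and restricts to $-\nu$ on $BG(\eps)$. Thus $-\nu$ transgresses to $F$, which gives the last assertion.
\end{proof}

We will use the one-parameter group
\[
 \kappa_t(x)=\frac{x}{x+e^{t/2}(1-x)}\qquad(0\le x\le1),
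\]
extended by the identity outside $[0,1]$. The function $\log\kappa_t'$ runs monotonically from $-t/2$ to $t/2$ on $[0,1]$. Hence $\kappa_t\in G$, $\nu(\kappa_t)=t$ and $|\kappa_t|_p=|t|$.

\begin{lemma}\label{lem:onto}
The map $\Phi:X(\eps)\to Y(\eps)$ is surjective on all homotopy groups.
\end{lemma}
\begin{proof}
The only nonzero homotopy groups of $Y(\eps)$ are $\pi_2=A_1$ and $\pi_3=A_2$. Translates of the $\kappa_t$ show that $\nu:G(\eps)\to A_1$ is surjective, so Proposition~\ref{prop:loop} settles degree two. Composition with the Hopf map sends $a\in A_1$ to $\pm a^2\in A_2$, since this is the obstruction to lifting the map $\mathbb{CP}^2\to K(A_1,2)$ determined by $a$. The squares generate $A_2$, which settles degree three.
\end{proof}

For $d\ge2$ we write $\cK_d(\eps)$ for the kernel of $\Phi_*:\pi_dX(\eps)\to\pi_dY(\eps)$.

\subsection{Summation on homotopy groups}

A \emph{graded set} over $I$ is a disjoint union $I'=\bigsqcup_{i\in I,\,k\ge0}I'_{i,k}$ of finite sets with $\#I'_{i,k}\le C2^{qk}$ for some $C$ and some $q<P$. We call $k$ the \emph{level}. A weight $\eps$ on $I$ determines the weight $\eps'$ on $I'$ that equals $\eps_i2^{-k}$ on $I'_{i,k}$. Adding a constant to all levels does not change $X(\eps')$.

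\begin{proposition}[Infinite sums]\label{prop:sum}
For $d\ge2$ there are homomorphisms $\Sigma_{I'}:\pi_dX(\eps')\to\pi_dX(\eps)$, one for each graded set $I'$, with the following properties.
\begin{enumerate}
\item They are compatible with all bijections over $I$ that preserve levels or add a constant to them.
\item If $I'=I'_1\sqcup I'_2$, then $\Sigma_{I'}(x)=\Sigma_{I'_1}(x|_{I'_1})+\Sigma_{I'_2}(x|_{I'_2})$.
\item For the graded set $I$ concentrated in level zero, $\Sigma_I$ is injective on $\cK_d(\eps)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The map of Proposition~\ref{prop:loop} becomes a weak equivalence after one suspension. Maps from $BG(\eps')$ to a connected loop space therefore extend over $\Omega X(\eps')$, uniquely up to homotopy. Consequently a homomorphism $\psi:G(\eps')\to G(\eps)$ induces $\psi_*:\pi_dX(\eps')\to\pi_dX(\eps)$, functorially in $\psi$. Conjugate homomorphisms induce the same map, because a connected loop space is simple. The projections and inclusions associated with a finite partition of the index set induce the projections and inclusions of homotopy groups.

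For $g\in G$ supported in $(-\infty,0)$, let $\lambda(g)$ be the product of two homeomorphisms: a copy of $g$ transported to $(\frac15,\frac25)$ by a fixed flat homeomorphism, and an affine copy of $\kappa_{-\nu(g)}$ on $[\frac35,\frac45]$. Then $\lambda$ is a homomorphism, $\nu\lambda=0$, and $|\lambda(g)|_p\le2|g|_p$. Fix disjoint compact intervals $B_1<B_2<\cdots$ in $(-2,-1)$ that converge to $-1$.

Choose an \emph{ordering} of $I'$, that is, a total order on each $I'_{i,k}$. For fixed $i$, list the elements over $i$ as $j_1,j_2,\ldots$, first by level and then by the chosen order. Given $g=(g_j)\in G(\eps')$, let $\psi(g)_i$ be the affine copy of $\lambda(g_{j_n})$ on $B_n$ for each $n$, and the identity elsewhere. The $n$-th copy has a distortion $u_n$ supported in $B_n$. For any $x,y$, at most two of the differences $u_n(y)-u_n(x)$ are nonzero. For $p>q$ sufficiently close to $P$, we get
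\[
 \Bigl|\sum_nu_n\Bigr|_p^p\le2^{p-1}\sum_n|u_n|_p^p\le C'\eps_i^p\sum_{k\ge0}2^{(q-p)k}\le C''\eps_i^p .
\]
The function $\sum_nu_n$ is continuous, since $\sup|u_n|\to0$. The exceptional sets of the copies, together with $-1$, form a countable closed set. Thus $\psi$ is a homomorphism $G(\eps')\to G(\eps)$, and we put $\Sigma_{I'}\coloneqq\psi_*$.

Using a subsequence of the $B_n$ changes $\psi$ by conjugation with a flat element of $G(\eps)$, which can be taken affine on the relevant intervals and on the gaps between them. This proves property~2 when the two parts carry the induced orderings. Property~1 is clear for bijections that preserve the orderings.

We next show that $\Sigma_{I'}$ does not depend on the ordering. Choose an integer $c\ge1$ such that $\#I'_{i,k}\le2^{n_k}$ for $n_k=c+2k$. Given two orderings, number each $I'_{i,k}$ from zero according to the second, and let $<_0$ be the first. For $1\le t\le n_k$, obtain $<_t$ from $<_{t-1}$ by moving to the front the elements whose $t$-th binary digit from the right is zero, keeping the order within both classes. This is radix sorting, and $<_{n_k}$ is the second ordering.

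The sets $I''_{i,k}=I'_{i,k}\times\{1,\ldots,n_k\}$ form a graded set, with a slightly larger exponent $q$. Pull $x\in\pi_dX(\eps')$ back along the projection $I''\to I'$ to a class $x''$. Order $I''_{i,k}$ first by $t$ and then by $<_{t-1}$, and call this ordering $A$. Define $B$ in the same way using $<_t$. The two orderings agree on each of the two subsets determined by the $t$-th digit. Property~2 gives $\Sigma_A(x'')=\Sigma_B(x'')$, and it also gives
\[
 \Sigma_A(x'')=\Sigma_{<_0}(x)+\Sigma_A(x''|_{t>1}),\qquad
 \Sigma_B(x'')=\Sigma_{<_{n_k}}(x)+\Sigma_B(x''|_{t<n_k}).
\]
The order-preserving bijection $t\mapsto t-1$ identifies the two last terms. The two orderings therefore give the same sum, and properties~1 and~2 hold in general.

For $I'=I$, the homomorphism $\psi$ factors through $G(\eps)\to G(\eps)\times A_1$, $g\mapsto(g,-\nu(g))$. The induced map of loop spaces factors through $\Omega X(\eps)\times BA_1$. Its second component kills $\cK_d(\eps)$: for $d>2$ because $BA_1$ is aspherical, and for $d=2$ by Proposition~\ref{prop:loop}. On $\cK_d(\eps)$ we thus have $\Sigma_I=\alpha_*$, where $\alpha$ transports $G(\eps)$ into a smaller interval. By Lemma~\ref{lem:inclusion}, $\alpha$ is a homology isomorphism. It induces a self-equivalence of the simple space $\Omega X(\eps)$, which proves property~3.
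\end{proof}

\section{The main theorems}\label{sec:main}

We prove that $\Phi:X(\eps)\to Y(\eps)$ is a homology equivalence, by induction on the degree and for all weights at once. The induction hypothesis cuts a large cycle into small cycles with boundedly many cells, to which Proposition~\ref{prop:sum} applies. We then construct the required sequence of subdivisions.

\subsection{A vanishing criterion for relative cycles}\label{subsec:criterion}

Let $D$ be the mapping cone of $\Phi:X\to Y$, with
\[
 D_n=C_{n-1}(X)\oplus C_n(Y),\qquad\partial(z,w)=(-\partial z,\Phi z+\partial w).
\]
Its basis elements, the nondegenerate simplices of $X$ and $Y$, are called \emph{cells}. For $c\in D$, let $\|c\|_p$ be the largest $p$-size of a cell of $c$, with $\|0\|_p=0$.

Let $D(\eps)$ be the mapping cone of $X(\eps)\to Y(\eps)$. It maps to the complex $D^+(\eps)$ of families $(c_i)\in D^I$ for which $\|c_i\|_{\ell^1}$ and $\|c_i\|_p/\eps_i$ are bounded, for some $p<P$. Throughout this subsection we fix $m\ge3$ and assume that
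\begin{equation}\label{eq:hyp}
 H_j(D(\eps))=0\qquad\text{for all }j<m\text{ and all weights }\eps .
\end{equation}
Both spaces are simply connected. The relative Hurewicz theorem and Lemma~\ref{lem:onto} therefore give
\begin{equation}\label{eq:hurewicz}
 H_m(D(\eps))\cong\pi_m(Y(\eps),X(\eps))\cong\cK_{m-1}(\eps).
\end{equation}

\begin{lemma}\label{lem:plus}
The map $H_j(D(\eps))\to H_j(D^+(\eps))$ is an isomorphism for $j\le m$.
\end{lemma}
\begin{proof}
Both sides turn finite partitions of $I$ into direct sums, the left side by \eqref{eq:hyp} and \eqref{eq:hurewicz}. We make two observations.

An element of $D^+(\eps)$ lifts to $D(\eps|_S)$ on each part $S$ of some finite partition. Indeed, write each $c_i$ as a signed sum of cells, and partition $I$ by the numbers of cells of each sign from $X$ and from $Y$.

An element of the kernel of $D(\eps)\to D^+(\eps)$ restricts to zero on each part of some finite partition. Indeed, it involves finitely many families of simplices. Partition $I$ according to which of their $i$-th members coincide and which lie in the image of each degeneracy operator.

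It follows that every cycle of $D^+(\eps)$ lifts to a cycle on each part of a finite partition. Likewise, a cycle of $D(\eps)$ whose image bounds is itself a boundary on each part of a finite partition. These statements give surjectivity and injectivity.
\end{proof}

\begin{lemma}[Uniform fillings]\label{lem:fill}
For $j<m$, $p<P$ and $n\ge1$ there are $p'\in[p,P)$ and $C$ with the following property. For every $\eta>0$, each cycle $c\in D_j$ with $\|c\|_{\ell^1}\le n$ and $\|c\|_p\le\eta$ bounds a chain $b$ with $\|b\|_{\ell^1}\le C$ and $\|b\|_{p'}\le C\eta$.
\end{lemma}
\begin{proof}
Otherwise choose exponents $p_i\ge p$ increasing to $P$, and for each $i\ge1$ a counterexample $(c_i,\eta_i)$ with $p'=p_i$ and $C=i$. The family $(c_i)$ is a cycle of $D^+((\eta_i))$. It bounds by \eqref{eq:hyp} and Lemma~\ref{lem:plus}, which is a contradiction for large $i$.
\end{proof}

\begin{proposition}[The vanishing criterion]\label{prop:criterion}
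Let $\eps$ be a weight on $I$, let $p<P$, and let $C>0$. Suppose that for $i\in I$ and $k\ge0$ we have cycles $c^i_k\in D_m$ and chains $b^i_k\in D_{m+1}$ such that
\[
 \partial b^i_k=c^i_k-c^i_{k+1},\qquad
 \|c^i_k\|_{\ell^1},\|b^i_k\|_{\ell^1}\le C2^{pk},\qquad
 \|c^i_k\|_p,\|b^i_k\|_p\le C\eps_i2^{-k}.
\]
Then the class of $(c^i_0)_{i\in I}$ in $H_m(D^+(\eps))$ is zero.
\end{proposition}
\begin{proof}
We first work with one index $i$, which we omit. All constants will be independent of $i$ and $k$. Let $D^{(k)}$ be spanned by the cells from $X$ of $p$-size at most $C\eps2^{-k}$ and the cells from $Y$ of size at most $C_1\eps2^{-k}$. By Lemma~\ref{lem:comparison}, these are subcomplexes for a suitable $C_1\ge C$.

To give every cell a definite level, form the mapping telescope $E$ of $D^{(0)}\supset D^{(1)}\supset\cdots$. Its basis elements of level $k$ are the symbols $[\sigma]_k$, for cells $\sigma$ of $D^{(k)}$, and the symbols $\langle\sigma\rangle_k$, of degree one higher, for cells $\sigma$ of $D^{(k+1)}$. We extend the symbols linearly and put
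\[
 \partial[\sigma]_k=[\partial\sigma]_k,\qquad
 \partial\langle\sigma\rangle_k=[\sigma]_k-[\sigma]_{k+1}-\langle\partial\sigma\rangle_k .
\]
The formulas $\mu[\sigma]_k=\sigma$ and $\mu\langle\sigma\rangle_k=0$ define a chain map $\mu:E\to D$. As a formal infinite sum,
\begin{equation}\label{eq:telescope}
 [c_0]_0=\partial\sum_{k\ge0}\bigl([b_k]_k+\langle c_{k+1}\rangle_k\bigr).
\end{equation}

We construct $s:E_j\to D_{j+1}$ for $j<m$, with $\partial s+s\partial=\mu$, by induction on $j$. For a basis element $e$ of level $k$, let $s(e)$ be a filling of the cycle $\mu e-s\partial e$ given by Lemma~\ref{lem:fill}. The boundary $\partial e$ has boundedly many terms, all of level at least $k$. Hence there are $p'<P$ and $C_2$ such that $\|s(e)\|_{\ell^1}\le C_2$ and $\|s(e)\|_{p'}\le C_2\eps2^{-k}$. Put
\[
 \zeta\coloneqq\mu-s\partial:E_m\longrightarrow D_m .
\]
For each basis element $e$ of level $k$, the chain $\zeta(e)$ is a cycle satisfying bounds of the same form. Moreover, $\zeta=\mu$ on cycles.

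Now let $i$ vary. Let $\widehat E_j$ be the group of families $(x^i)$ of formal sums of degree $j$ whose parts of level $k$ have $\ell^1$-norm $O(2^{pk})$, uniformly in $i$. Write an element $x\in\widehat E_m$ as a sum of terms $e_l$ indexed by a graded set $I'$. Here each $e_l$ is zero or, up to sign, a basis element whose level is that of $l$. The family $(\zeta(e_l))_{l\in I'}$ is a cycle of $D^+(\eps')$. By Lemma~\ref{lem:plus} and \eqref{eq:hurewicz} it defines an element of $\cK_{m-1}(\eps')$, and we set
\[
 \Theta(x)\coloneqq\Sigma_{I'}\bigl[(\zeta(e_l))_{l\in I'}\bigr]\in\pi_{m-1}X(\eps).
\]
Any such expression for $x$ consists of a reduced one, zero terms, and pairs of opposite terms. The reduced expression is unique up to a level-preserving bijection. Properties~1 and~2 of Proposition~\ref{prop:sum} therefore show that $\Theta$ is well defined and additive.

The homomorphism $\Theta$ vanishes on $\partial\widehat E_{m+1}$. To see this, write $x\in\widehat E_{m+1}$ as a sum of terms $f_l$ indexed by a graded set $I'$. Adding zero terms if necessary, write $\partial f_l=\sum_{a=0}^ne_{l,a}$ with $n$ independent of $l$. We can arrange that $e_{l,a}$ has the level of $l$ for $a>0$, and that $e_{l,0}$ has the next level. The same two properties give
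\[
 \Theta(\partial x)=\sum_{a=0}^n\Sigma_{I'}\bigl[(\zeta(e_{l,a}))_l\bigr]
 =\Sigma_{I'}\bigl[(\partial\mu f_l)_l\bigr]=0,
\]
because $(\mu f_l)_l$ belongs to $D^+(\eps')$.

By \eqref{eq:telescope}, $\Theta$ vanishes on $([c_0^i]_0)_i$. This element can be indexed by finitely many copies of $I$ in level zero, so its image is $\Sigma_I[(c_0^i)_i]$. Property~3 of Proposition~\ref{prop:sum} completes the proof.
\end{proof}

\subsection{Subdivision and rounding}

In the next two lemmas we fix a finite poset $V$, a $d$-cycle $z$ of $\N V$, and an exponent $p<P$. The letter $C$ denotes constants depending only on these data. Let $\eta>0$, and let $\rho:V\to\cE$ be a functor, with intervals $J_v$ and morphisms $g_{vw}$, such that $|g_{vw}|_p\le\eta$ for all $v\le w$.

\begin{lemma}[Subdivision]\label{lem:subdivision}
There are a poset $T=\bigsqcup_{k\ge0}T_k$ with $T_0=V$, and an extension $\rho:T\to\cE$, with the following properties.
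\begin{enumerate}
\item The inclusion $\N V\to\N T$ is a weak equivalence.
\item On $T_k\cup T_{k+1}$, the simplices defined by $\rho$ have $p$-size at most $2\eta2^{-k}$.
\item There are $d$-cycles $z_k$ on $T_k$ and chains $t_k$ on $T_k\cup T_{k+1}$ with
\[
 z_0=z,\qquad\partial t_k=z_{k+1}-z_k,\qquad\|z_k\|_{\ell^1},\|t_k\|_{\ell^1}\le C2^{pk}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For $v\le w$ and $k\ge1$, continuity and superadditivity of the variation give at most $2^{pk}$ points that divide $J_v$ into intervals on which $u_{g_{vw}}$ has $p$-variation at most $\eta2^{-k}$. Let $S_{v,k}$ be the union of these sets over $w$, and put $S_{v,0}=\emptyset$.

Order $Q=V\times\{0,1,2,\ldots\}$ by declaring $(v,k)\le(w,l)$ when $v\le w$ and $k\ge l$. For $q=(v,k)$, divide $J_v$ at all points of
\[
 \bigcup_{w\ge v,\ l\le k}g_{vw}^{-1}(S_{w,l}).
\]
This gives at most $C2^{pk}$ closed intervals of positive length, which we call pieces. Let $L_q$ be the linear graph whose vertices are the pieces and whose edges join adjacent pieces. For $q\le q'$, each piece is carried into a unique piece, and adjacent pieces go to equal or adjacent ones. Thus $q\mapsto L_q$ is a functor to simplicial complexes. We denote its maps by $g_*$.

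Let $T$ consist of the pairs $(q,e)$, where $e$ is a vertex or an edge of $L_q$. Put $(q,e)\le(q',e')$ when $q\le q'$ and $g_*e$ is a face of $e'$. Let $T_k$ be the part over $V\times\{k\}$. Each $L_{(v,0)}$ is a point, so $T_0=V$. Send $(q,e)$ to the union of the one or two pieces belonging to $e$, and use the germs of the $g_{vw}$ as morphisms. This extends $\rho$ and satisfies property~2.

The part of $T$ lying over $\{q'\in Q:q'\le q\}$ deformation retracts, by $g_*$, onto the face poset of $L_q$, which is contractible. By Theorem~A, $\N T\to\N Q$ is a weak equivalence. Since $\N Q$ deformation retracts onto $\N(V\times\{0\})$, property~1 follows.

Let $W$ be the chain complex generated by the elements $\sigma\otimes c$, where $\sigma=(q_0<\cdots<q_n)$ and $c$ is a simplicial chain of $L_{q_0}$. Its differential is
\[
 \partial(\sigma\otimes c)=d_0\sigma\otimes g_*c+\sum_{j=1}^n(-1)^jd_j\sigma\otimes c+(-1)^n\sigma\otimes\partial c,
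\]
where terms involving $d_0\sigma$ are omitted for $n=0$. The rule $(j,e)\mapsto(q_j,g_*e)$ is an order-preserving map to $T$ from the product of $\{0<\cdots<n\}$ with the face poset of $L_{q_0}$. Apply it to the shuffle product of the fundamental $n$-simplex with the barycentric subdivision of $c$. By naturality of these operations, this defines a chain map $W\to C_*(\N T)$, bounded in $\ell^1$-norm in each degree.

Let $a_q$ be the leftmost vertex of $L_q$. For $q<q'$, let $c_{qq'}$ be the edge path in $L_{q'}$ from $a_{q'}$ to $g_*a_q$. Since the graphs are trees, $c_{qq''}=c_{q'q''}+g_*c_{qq'}$. This identity and $\partial c_{qq'}=g_*a_q-a_{q'}$ show that
\[
 \sigma\longmapsto\sigma\otimes a_{q_0}+(-1)^nd_0\sigma\otimes c_{q_0q_1}
\]
is a chain map $C_*(\N Q)\to W$. A path in $L_{(v,k)}$ has at most $C2^{pk}$ edges. We may therefore take $z_k$ to be the image of $z\times\{k\}$ in $C_*(\N T)$, and $t_k$ the image of the suitably oriented prism between $z\times\{k\}$ and $z\times\{k+1\}$.
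\end{proof}

\begin{lemma}[Rounding]\label{lem:rounding}
Suppose that $y\coloneqq\Phi\rho:\N T\to Y$ is nullhomotopic on $\N V$. Then there is a homotopy from $y$ to a map $y'=(F',\gamma')$ with the following properties.
\begin{enumerate}
\item The map $y'$ is zero on $\N V$.
\item Over $T_k\cup T_{k+1}$, the homotopy has size at most $C\eta2^{-k}$.
\item On $T_k\cup T_{k+1}$, the cochain $F'$ takes values in $\eta2^{-k-1}\Z$, and $\gamma'$ takes values in $\eta^24^{-k-1}\Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $y=(F,\gamma)$. By Lemma~\ref{lem:subdivision}, $y$ is nullhomotopic on $\N T$, and $H^*(\N T,\N V;\R)=0$. In particular, a primitive on $\N V$ of a cocycle on $\N T$ extends to a primitive on $\N T$. Since $\N V$ is a fixed finite complex, we can write $F=\delta\theta$ with $|\theta|\le C\eta$ on $\N V$.

Define $\theta'$ to be zero on $\N V$. On any other edge, obtain it by rounding $\theta$ down to $\eta2^{-k}\Z$, where $k$ is the largest index such that $T_k$ contains a vertex of the edge. Put $a=\theta'-\theta$. Then $|a|\le C\eta2^{-k}$ on $T_k\cup T_{k+1}$, and $y^{a,0}=(F',\gamma_1)$ with $F'=\delta\theta'$.

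Applying \eqref{eq:gauge} to $y^{a,0}$ with the cochains $(-\theta',0)$ gives $(0,\gamma_1-F'\smile\theta')$. This map is nullhomotopic, so Lemma~\ref{lem:gauge} gives
\[
 \gamma_1-F'\smile\theta'=\delta\beta .
\]
On $\N V$ the left side equals $\gamma_1$ and is bounded by $C\eta^2$. We can therefore choose $\beta$ with $|\beta|\le C\eta^2$ on $\N V$. Define $\beta'$ to be zero on $\N V$, and elsewhere round $\beta$ down to $\eta^24^{-k}\Z$, with $k$ chosen as before. For $b=\beta'-\beta$ we obtain
\[
 y'\coloneqq y^{a,b}=(\delta\theta',\ \delta\theta'\smile\theta'+\delta\beta').
\]
This gives properties~1 and~3. Property~2 follows from Lemma~\ref{lem:gauge}, the bounds on $a$ and $b$, and the bound on $y$ given by Lemmas~\ref{lem:comparison} and~\ref{lem:subdivision}.
\end{proof}

Let $Y_\Q\subset Y$ consist of the simplices with rational cochains. It is the homotopy fiber of the cup square $K(\Q,2)\to K(\Q,4)$, that is, the rationalization of $S^2$. Thus every cycle of degree at least three in $Y_\Q$ bounds, and a two-cycle bounds if $F$ evaluates to zero on it.

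\begin{lemma}\label{lem:rational}
Let $\mathcal S$ be a finite set of $j$-simplices of $Y_\Q$. There are a constant $C$ and a finite set $\mathcal S'$ of simplices of $Y_\Q$ such that every boundary $c$ of $Y_\Q$ supported in $\mathcal S$ has a filling supported in $\mathcal S'$, of $\ell^1$-norm at most $C\|c\|_{\ell^1}$.
\end{lemma}
\begin{proof}
These boundaries form a free abelian group of finite rank. Choose a filling for each element of a basis and extend linearly. The bound follows from the equivalence of norms in finite dimension.
\end{proof}

\subsection{The homotopy type and its consequences}

\begin{proposition}\label{prop:main}
For every weight $\eps$, the map $\Phi:X(\eps)\to Y(\eps)$ is a weak equivalence.
\end{proposition}
\begin{proof}
Both spaces are simply connected, and $\Phi$ is surjective on $\pi_2$. Hence \eqref{eq:hyp} holds for $m=3$. Assume that it holds for some $m\ge3$, and put $d=m-1$. By \eqref{eq:hurewicz}, induction and Whitehead's theorem, it suffices to show that $\cK_d(\eps)=0$ for every weight $\eps$.

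Represent $x\in\cK_d(\eps)$ by a functor $V\to\cE(\eps)$, where $V$ is a finite poset whose nerve triangulates $S^d$. Let $z$ be the fundamental cycle. There are $p<P$ and $C_0$ such that the $i$-th component $\rho$ of this functor satisfies the hypotheses of Lemmas~\ref{lem:subdivision} and~\ref{lem:rounding} with $\eta=C_0\eps_i$. We apply the lemmas to each component and omit $i$. All constants below are independent of $i$ and $k$.

Let $H$ be the prism operator of the homotopy in Lemma~\ref{lem:rounding}, so that $\partial H+H\partial=y'-\Phi\rho$. For a chain $t$ of $\N T$ put $\Psi t=(\rho t,Ht)\in D$. Then
\begin{equation}\label{eq:psi}
 \partial\Psi t=-\Psi\partial t+(0,y't).
\end{equation}

For $\tau>0$, the rescaling $(F,\gamma)\mapsto(\tau F,\tau^2\gamma)$ is an automorphism of $Y$ that multiplies sizes by $\tau$. After rescaling by $\tau_k=2^{k+1}/\eta$, the simplices of $y'z_k$ and $y't_k$ have bounded integer cochains. They therefore belong to one finite set of simplices of $Y_\Q$.

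The rescaled cycle $y'z_k$ bounds in $Y_\Q$. This is automatic for $d\ge3$, and for $d=2$ it holds because $F'$ is exact on $\N T$. Apply Lemma~\ref{lem:rational} and undo the rescaling. We obtain a chain $w_k$ with
\[
 \partial w_k=y'z_k,\qquad\|w_k\|_{\ell^1}\le C2^{pk},\qquad\|w_k\|_p\le C\eta2^{-k}.
\]
We take $w_0=0$, which is possible because $y'z_0=0$.

The chain $y't_k+w_k-w_{k+1}$ is a cycle of degree $m\ge3$. Since $\tau_{k+1}=2\tau_k$, its rescaling by $\tau_k$ is again supported in a finite set of simplices of $Y_\Q$ independent of $i$ and $k$. A second application of Lemma~\ref{lem:rational} gives a chain $w_k'$ with
\[
 \partial w'_k=y't_k+w_k-w_{k+1},\qquad\|w'_k\|_{\ell^1}\le C2^{pk},\qquad\|w'_k\|_p\le C\eta2^{-k}.
\]
Put
\[
 c_k\coloneqq\Psi z_k-(0,w_k),\qquad b_k\coloneqq\Psi t_k-(0,w'_k).
\]
By \eqref{eq:psi}, $\partial c_k=0$ and $\partial b_k=c_k-c_{k+1}$. Lemmas~\ref{lem:subdivision} and~\ref{lem:rounding} give the remaining bounds required by Proposition~\ref{prop:criterion}. The family of cycles $c_0$ is therefore zero in $H_m(D^+(\eps))$.

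On $\N V$, the homotopies of Lemma~\ref{lem:rounding} have size $O(\eps_i)$ and end at the zero map. Together they form a nullhomotopy of $\N V\to Y(\eps)$. This defines an element of $\pi_m(Y(\eps),X(\eps))$ with boundary $x$. Its Hurewicz image in $H_m(D^+(\eps))$ is, up to sign, the class of the family $c_0=(\rho z,Hz)$. Lemma~\ref{lem:plus} and \eqref{eq:hurewicz} now give $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Lemma~\ref{lem:compact} and Proposition~\ref{prop:main}, with $I$ a point, give $B\Gamma\simeq X\simeq Y$.

Let $\widetilde Y\to Y$ be the Kan fibration obtained by adjoining a one-cochain $\theta$ with $\delta\theta=F$. The map $(F,\gamma,\theta)\mapsto(\theta,\gamma-F\smile\theta)$ identifies $\widetilde Y$ with $C^1\times Z^3$. The first factor is contractible, so the second projection $\widetilde Y\to Z^3=K(\R,3)$ is a weak equivalence.

A simplex of $\N\cE_{\wG}$ is a simplex of $X$ together with distortions $u_{ab}$ satisfying $u_{ab}+u_{bc}=u_{ac}$. In terms of $\theta_{ab}\coloneqq-u_{ab}(x_a)$, this condition reads $\delta\theta=F$. Hence $\N\cE_{\wG}=X\times_Y\widetilde Y$, and its projection to $\widetilde Y$ is a weak equivalence. The resulting weak equivalence $\N\cE_{\wG}\to K(\R,3)$ is given by the cocycle
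\begin{equation}\label{eq:gv}
 (\gamma-F\smile\theta)_{0123}=\int_{x_1}^{x_0}u_{23}\,du_{12}.
\end{equation}
The sum of this cocycle and $\int_{x_1}^{x_0}u_{12}\,du_{23}$ is the coboundary of $\frac12\bigl(u_{12}(x_0)^2-u_{12}(x_1)^2\bigr)$. For $C^2$ maps with $u_{ab}=\log g_{ab}'$, the integral $\int_{x_1}^{x_0}u_{12}\,du_{23}$ is the Bott--Thurston cocycle, which represents the Godbillon--Vey class \cite{CM}. Thus \eqref{eq:gv} extends that class, up to the choice of sign.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:concordance}]
Let $\iota:K(\R,3)\to Y$ be the inclusion $\gamma\mapsto(0,\gamma)$. The composite $B\Gamma^r\to B\Gamma\simeq Y$ factors through $\widetilde Y$. By the preceding proof it is homotopic to $\iota\circ(\pm\gv)$. The two structures are therefore concordant as $\Gamma$-structures if and only if the maps $\iota\circ(\pm\gv(\mathcal F_0))$ and $\iota\circ(\pm\gv(\mathcal F_1))$ are homotopic. By Lemma~\ref{lem:gauge}, this holds exactly when the two classes agree.
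\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
A flat homeomorphism $\R\to(-\infty,0)$ identifies $G$ with $G(\eps)$ for a one-point index set. Propositions~\ref{prop:loop} and~\ref{prop:main} give $H_*(G)\cong H_*(\Omega Y)$. The looping of a cup product of classes of positive degree vanishes, so $\Omega Y\simeq K(\R,1)\times K(\R,2)$. In positive degrees, the integral homology groups of these factors are the exterior and symmetric powers of the rational vector space $\R$, respectively. The K\"unneth theorem gives the formula.
\end{proof}

Finally, we show that conditions~2 and~3 in the definition of an admissible map cannot simply be omitted.

\begin{proposition}\label{prop:nobound}
Let $\Gamma'$ be the groupoid of germs of increasing homeomorphisms that are of class $C^r$, with positive derivative, outside a countable closed set. Then $B\Gamma'$ is weakly contractible.
\end{proposition}
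\begin{proof}
Let $G'$ be the corresponding group of homeomorphisms with compact support in $(-\infty,0)$. With the bounds omitted, the proofs of Lemmas~\ref{lem:compact} and~\ref{lem:inclusion} and of the first assertion of Proposition~\ref{prop:loop} give a homology equivalence $BG'\to\Omega B\Gamma'$. Following Mather \cite{MatherVan}, let $\psi:G'\to G'$ place a copy of $g$ in every interval $B_n$. It is the commuting product of the copy $\alpha$ in $B_1$ and a homomorphism conjugate to $\psi$. Hence $\psi_*=\alpha_*+\psi_*$ on the homotopy groups of $\Omega B\Gamma'$, and $\alpha_*=0$. As in Proposition~\ref{prop:sum}, $\alpha_*$ is also bijective, so these groups vanish.
\end{proof}

\end{document}
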